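\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Existence of Ulrich bundles over arbitrary commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ulrich bundles; finite morphisms; mixed characteristic; Frobenius morphism; quiver representations}
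\subjclass[2020]{14J60, 14G17, 13C14, 16G20}

\begin{abstract}
Eisenbud and Schreyer posed the existence problem for Ulrich sheaves over a field, and Krashen and Lieblich formulated it for finite morphisms over an arbitrary base. Over a field, existence is now known to fail for a fixed polarization and to hold for its large multiples. In this article, we treat the problem over rings. Let $B$ be any commutative ring, and let $X\to\bP^n_B$ be finite locally free, with $X$ having integral geometric fibres over $B$. We prove that, for every large multiple of the polarization, there is a single vector bundle on $X$ which is Ulrich on all fibres. If $B$ is regular of characteristic $p$, an Ulrich sheaf exists for the polarization itself. As applications, we obtain Ulrich bundles over rings of $S$-integers and Ulrich modules in mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

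Let $H$ be an ample line bundle on a projective variety $X$ of dimension $n$. A nonzero coherent sheaf $E$ is called Ulrich if the twists $E\otimes H^{-1},\dots,E\otimes H^{-n}$ have no cohomology. When $H=f^*\cO(1)$ for a finite morphism $f:X\to\bP^n$, this means that $f_*E$ is trivial, so that the section ring of $H$ acts by matrices of forms. Eisenbud and Schreyer \cite{ES03} used these sheaves in elimination theory and asked whether they always exist.

Both descriptions make sense over any commutative ring. Krashen and Lieblich \cite{KL} formulated the existence problem over an arbitrary base, where it becomes the problem of representing the Clifford algebra of a finite morphism; see also \cite{BP} for finite morphisms over a field. For hypersurfaces and complete intersections there are explicit constructions by linearizing forms \cite{Ch,HUB}. We know of no general existence theorem over a base other than a field.

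Over a field, the problem has recently been clarified. Anghel \cite{An} found polarized complex surfaces with no Ulrich sheaf, and Lopez \cite{Lo} gave examples in higher dimension. For large multiples of a polarization, existence was proved by Coskun and Huizenga \cite{CH} for smooth complex surfaces, and by Coskun and Nuer \cite{CN} for all integral Cohen--Macaulay projective varieties. Pine \cite{Pi} showed that in characteristic $p$ the Frobenius direct image passes from a large multiple back to the given polarization, and so obtained Ulrich bundles on all smooth polarized surfaces in that characteristic.

In this article, we prove existence over every commutative ring for families with integral geometric fibres. Anghel's examples force us to allow multiples of the polarization.

There are two obstacles to deducing this from the case of a field. First, an Ulrich bundle on one fibre may be obstructed, so there is already a difficulty over a local ring. Second, in a family of bundles with the correct Hilbert polynomial, the Ulrich condition fails along a \emph{divisor}. Over a base of positive dimension, a general choice will therefore usually fail on some fibres, and one has to make certain determinants into units.

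\begin{theorem}\label{thm1}
Let $B$ be a commutative ring, let $n\ge1$, and let $f:X\to\bP^n_B$ be a finite locally free morphism such that the geometric fibres of $X\to\Spec B$ are integral. Let $H$ be a line bundle on $X$ some positive power of which is $f^*\cO(1)$. There is an integer $q_0$ such that, for every $q\ge q_0$, there is a vector bundle $U_q$ of positive rank on $X$ with
\[
H^i(X,U_q\otimes H^{-jq})=0\qquad(i\ge0,\ 1\le j\le n).
\]
\end{theorem}

Over a regular base of positive characteristic, no multiple is needed.

\begin{theorem}\label{thm2}
In the situation of Theorem \ref{thm1}, suppose that $B$ is a regular Noetherian $\mathbb F_p$-algebra. Then there is a coherent sheaf $E$ on $X$ with $f_*E\cong\cO_{\bP^n_B}^{\oplus N}$ for some $N>0$. If $X$ is smooth over $B$, then $E$ can be taken locally free.
\end{theorem}

We describe the proof of Theorem \ref{thm1}. Pull $X$ back along the symmetrization map $(\bP^1)^n\to\bP^n$ to obtain a cover $Y$. On $Y$ we take the kernel of a map
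\[
L_0\otimes_BP_0\longrightarrow\bigoplus_{k=1}^nL_k\otimes_BP_k,
\]
where the $P_k$ are projective modules and the line bundles $L_k$ are perturbations of $\cO(m,2m,\dots,nm)$. Line bundles of this shape go back to Eisenbud and Schreyer \cite[Theorem 6.1]{ES09}. They were used to construct approximations to Ulrich sheaves in \cite{IMW,Pi}.

In Section \ref{sec3} we show that the multiplication maps between the relevant cohomology groups are stable on every fibre. In Section \ref{sec2} we show that stability gives exact vanishing over the ring. For this we choose one map which is surjective on cohomology and another which is injective. These conditions fail only in high codimension. A third map, found by solving \emph{linear} equations, then cancels the kernel of the first against the cokernel of the second.

This last argument needs no morphism to $\bP^n_B$. It also gives the following result, whose case over an algebraically closed field is in \cite{Pi}.

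\begin{theorem}\label{thm3}
Let $X$ be a flat projective scheme of finite presentation over a commutative ring $B$, with integral geometric fibres of dimension $n\ge1$. There is a vector bundle $E$ of positive rank on $X$ with $H^i(X,E)=0$ for all $i$. In particular, if $n=1$, then $X$ carries an Ulrich bundle over $B$ for every polarization.
\end{theorem}

Over local and arithmetic bases, the morphism $f$ exists automatically.

\begin{cor}\label{cor}
Let $B$ be a Noetherian local ring or a ring of $S$-integers in a number field. Let $X$ be flat and projective over $B$, with integral Cohen--Macaulay geometric fibres of dimension $n\ge1$, and let $H$ be ample. Then $X$ carries an Ulrich bundle over $B$ with respect to $H^q$ for every $q\gg0$.

If $B$ is a regular local ring of any characteristic and $q$ is sufficiently large and divisible, then the localization of $\bigoplus_{t\ge0}H^0(X,H^{qt})$ at its homogeneous maximal ideal has an Ulrich module.
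\end{cor}

Until Section \ref{reduction}, the ring $B$ is a finitely generated $\bZ$-algebra of Krull dimension $\delta$. Projective modules are finitely generated, and the connected components of $\Spec B$ are treated separately.

\section{Existence of acyclic bundles over a ring}\label{sec2}

In this section, we give a criterion for a family to carry a vector bundle with several prescribed acyclic twists. Its hypotheses involve only the geometric fibres.

\begin{definition}
Let $X$ be flat and projective over $B$ of relative dimension $n$, and let $H$ be ample. A $B$-flat coherent sheaf $E$, nonzero on every fibre, is \emph{Ulrich over $B$} with respect to $H$ if $R\Gamma(X,E\otimes H^{-j})=0$ for $1\le j\le n$.
\end{definition}

These complexes are perfect and commute with base change, so it is equivalent to require that $E$ be Ulrich on every fibre. If $B'$ is a nonzero finite free $B$-algebra, direct image along $X_{B'}\to X$ preserves local freeness and vanishing of cohomology. We may therefore make such extensions freely, and they do not change $\delta$. They allow the following simple form of general position; compare \cite{GLL}.

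\begin{lemma}\label{avoid}
Let $\cA$ be a projective $B$-module, and let $F$ be a closed subset of its total space having codimension greater than $\delta$ in every fibre. After a finite free extension of $B$, there is an element of $\cA$ whose graph is disjoint from $F$.
\end{lemma}

\begin{proof}
Pulling back along a surjection from a free module, we may assume $F\subset\Spec B[y_1,\dots,y_M]$. Then $\dim F\le M-1$. The monic polynomials $h_1=y$, $h_{i+1}=1+h_1\cdots h_i$ are pairwise comaximal in $\bZ[y]$. Hence some $h_{i_1}(y_1)$ vanishes at no generic point of $F$, and intersecting with its zero locus lowers $\dim F$. Repeating this with $y_2,\dots,y_M$ leaves the empty set. Take $B'=B[y_1,\dots,y_M]/(h_{i_1}(y_1),\dots,h_{i_M}(y_M))$.
\end{proof}

For a subspace $U$ of a nonzero finite-dimensional vector space $V$, write $\mu(U)=\dim U/\dim V$.

\begin{definition}
A pairing $V\otimes T\to W$ of nonzero finite-dimensional vector spaces is \emph{stable} if $VT=W$ and $\mu(UT)>\mu(U)$ for every subspace $0\ne U\subsetneq V$.
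\end{definition}

\begin{theorem}\label{criterion}
Let $Y$ be flat and projective over $B$, with fibres of dimension $n$. Let $L_0,\dots,L_r$ and $N_1,\dots,N_r$ be line bundles on $Y$, and let $\nu_1,\dots,\nu_r$ be integers. For $1\le j,k\le r$ put
\[
T_k=H^0(L_k\otimes L_0^{-1}),\qquad V_j=H^{\nu_j}(L_0\otimes N_j),\qquad W_{jk}=H^{\nu_j}(L_k\otimes N_j).
\]
Suppose that on every geometric fibre:
\begin{enumerate}
\item[(a)] these line bundles have no other cohomology, and $L_k\otimes L_0^{-1}$ is globally generated;
\item[(b)] the pairings $V_j\otimes T_k\to W_{jk}$ are stable;
\item[(c)] the matrix $(\dim W_{jk})$ is invertible over $\mathbb Q$, and the solution of the system $\sum_kx_k\dim W_{jk}=\dim V_j$ satisfies $x_k>0$ and $\sum_kx_k<1$.
\end{enumerate}
Then there is a vector bundle $E$ of positive rank on $Y$ with $R\Gamma(Y,E\otimes N_j)=0$ for all $j$.
\end{theorem}

Over a field, results of this kind come from semi-invariants of quivers \cite{Ki,SV}. The incidence counts in Step 2 below are of the type used for kernel bundles in \cite{CHS,Pi}.

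\begin{proof}
By (a), the modules $T_k,V_j,W_{jk}$ are projective and commute with base change. Let $v_j=\rk V_j$ and $w_{jk}=\rk W_{jk}$.

\smallskip\noindent
\emph{Step 1: The multiplicities.} Cramer's rule in the ring $K_0(B)$ gives classes $\xi_0,\dots,\xi_r$ with
\[
[V_j]\,\xi_0=\sum_{k=1}^r[W_{jk}]\,\xi_k,\qquad \xi_0=\pm\det([W_{jk}]).
\]
By (c), we can choose the sign so that their ranks $\theta_0,\dots,\theta_r$ are positive and $\theta_0>\sum_{k\ge1}\theta_k$. Put $\kappa=\delta+1$ and let $t$ be a large integer. By Serre's splitting theorem \cite[Chapter IV]{Ba}, every class of rank at least $\delta$ is the class of a projective module. So there are projective modules $Q^+,Q^-,P_k$ with
\[
[Q^\pm]=t\xi_0\pm\kappa,\qquad [P_k]=t\xi_k\quad(1\le k\le r).
\]
Set $\cA^\pm=\Hom(Q^\pm,\bigoplus_kT_k\otimes P_k)$. An element $\varphi^\pm\in\cA^\pm$ induces maps
\[
\widetilde\varphi^\pm:L_0\otimes Q^\pm\to\bigoplus_kL_k\otimes P_k,\qquad
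\varphi_j^\pm:V_j\otimes Q^\pm\to\bigoplus_kW_{jk}\otimes P_k .
\]
For $\varphi_j^\pm$, the class of the source minus the class of the target is $\pm\kappa[V_j]$. Consider the following conditions, which together define an open subset of the total space of $\cA^+\oplus\cA^-$:
\begin{enumerate}
\item[(1)] each $\varphi_j^-$ is injective;
\item[(2)] each $\varphi_j^+$ is surjective, with kernel $K_j$;
\item[(3)] the contraction map $(Q^+)^\vee\to\bigoplus_j\Hom(K_j,V_j)$ is surjective;
\item[(4)] $\widetilde\varphi^+$ and $\widetilde\varphi^-$ are surjective.
\end{enumerate}

\smallskip\noindent
\emph{Step 2: For $t\gg0$, these conditions fail in codimension greater than $\delta$ on every geometric fibre.} Fix such a fibre. Put $\mathbf V=\bigoplus_jV_j^{\oplus\kappa v_j}$ and $\mathbf W_k=\bigoplus_jW_{jk}^{\oplus\kappa v_j}$. For a subspace $U\subset\mathbf V$, let
\[
\theta(U)=\sum_{k\ge1}\theta_k\dim(UT_k)-\theta_0\dim U .
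\]
Each $(V_j;W_{j1},\dots,W_{jr})$ is a representation of the quiver with one source, $r$ sinks and arrow spaces $T_k$. By (b) and the equality $\sum_k\theta_kw_{jk}=\theta_0v_j$, it is stable in the sense of King \cite{Ki} for the weight $(-\theta_0,\theta_1,\dots,\theta_r)$. By (c), these $r$ representations have distinct dimension vectors. They are therefore pairwise nonisomorphic simple objects in the abelian category of semistable representations, each with only scalar endomorphisms. Hence $\theta(U)\ge0$, and
\begin{equation}\label{equality}
\theta(U)=0\quad\Longrightarrow\quad U=\bigoplus_jV_j\otimes C_j
\end{equation}
for subspaces $C_j$ of the multiplicity spaces.

For $z\in\mathbf V\otimes Q^\pm$, let $U_z$ be the smallest subspace with $z\in U_z\otimes Q^\pm$. Write $z=\sum u_a\otimes e_a$, where the $u_a$ are a basis of $U_z$ and the $e_a$ are linearly independent. This shows that the linear map $\varphi^\pm\mapsto\varphi^\pm(z)$ has image $\bigoplus_kU_zT_k\otimes P_k$. The vectors $z$ with $\dim U_z=u$ vary in dimension at most $u(t\theta_0+\kappa)+(\dim\mathbf V)^2$. Stratifying by $u$ and the numbers $\dim U_zT_k$, we find that
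\[
\Sigma^\pm=\{\varphi^\pm:\varphi^\pm(z)=0\text{ for some $z$ with }\theta(U_z)>0\}
\]
has codimension at least $t-C$, where $C$ is independent of $t$ and of the fibre. We may discard $\Sigma^\pm$.

For (1), regard $V_j$ as a summand of $\mathbf V$. A nonzero $z\in\ker\varphi_j^-$ now has $U_z=V_j$. Such a vector imposes $t\theta_0v_j$ conditions and varies in dimension at most $(t\theta_0-\kappa)v_j$. So (1) fails in codimension at least $\kappa$.

For (2), let $y=(y_k)$ be a nonzero functional on $\bigoplus_kW_{jk}\otimes P_k$, and let $U\subset V_j$ be the largest subspace with $y_k(UT_k\otimes P_k)=0$ for all $k$. Then $U\ne V_j$ by (b). The equation $y\circ\varphi_j^+=0$ imposes $(v_j-\dim U)(t\theta_0+\kappa)$ conditions. For fixed $U$, the functional $y$ varies in dimension at most $\sum_kt\theta_k(w_{jk}-\dim UT_k)$. The difference of these numbers is
\[
t\,\theta(U)+\kappa(v_j-\dim U).
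\]
Thus $U=0$ contributes a set of codimension at least $\kappa$, and the subspaces $U\ne0$ contribute a set of codimension at least $t-v_j^2$.

For (3), assume (2). Since $\dim K_j=\kappa v_j$, we can identify $\mathbf V$ with $\bigoplus_jV_j\otimes K_j^\vee$. The inclusions $K_j\subset V_j\otimes Q^+$ define a vector $z\in\mathbf V\otimes Q^+$ killed by $\varphi^+$, and $U_z$ is the image of the map in (3). By \eqref{equality}, $U_z=\bigoplus_jV_j\otimes C_j$ with $C_j\subset K_j^\vee$. An element of $K_j$ annihilated by $C_j$ is zero in $V_j\otimes Q^+$. So $C_j=K_j^\vee$, and (3) holds.

Finally, by global generation, (4) fails in codimension at least $t(\theta_0-\sum_{k\ge1}\theta_k)-\kappa+1-n$.

\smallskip\noindent
\emph{Step 3: Cancellation.} By Lemma \ref{avoid}, after extending $B$ we can choose $\varphi^\pm$ satisfying (1)--(4) on every fibre. Then $K_j=\ker\varphi_j^+$ and $D_j=\operatorname{coker}\varphi_j^-$ are projective modules with the same class $\kappa[V_j]$. By Bass's cancellation theorem \cite[Chapter IV]{Ba}, stably isomorphic projective modules of rank greater than $\delta$ are isomorphic. Hence $K_j\cong D_j$.

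Any $\psi\in\cA^+$ induces maps $K_j\to D_j$ by restricting $\psi_j$ and projecting. We claim that the resulting linear map
\begin{equation}\label{onto}
\cA^+\longrightarrow\bigoplus_j\Hom(K_j,D_j)
\end{equation}
is surjective. Fix $j$, $\chi\in K_j^\vee$ and $v\in V_j$. By (3), there is $\lambda\in(Q^+)^\vee$ inducing $\chi\otimes v$ on $K_j$ and zero on $K_i$ for $i\ne j$. For $w\in\bigoplus_kT_k\otimes P_k$, the element $\psi=\lambda\otimes w$ induces $\chi\otimes\overline{vw}$ on $K_j$ and zero on the other $K_i$. The classes $\overline{vw}$ generate $D_j$, because $V_jT_k=W_{jk}$. This proves the claim.

Choose $\psi$ mapping to a tuple of isomorphisms under \eqref{onto}. Then all the block matrices
\[
\begin{pmatrix}\varphi_j^+&0\\ \psi_j&\varphi_j^-\end{pmatrix}
\]
are isomorphisms. By (4), the corresponding map $L_0\otimes(Q^+\oplus Q^-)\to(\bigoplus_kL_k\otimes P_k)^{\oplus2}$ is surjective. Its kernel $E$ is a vector bundle of rank $2t(\theta_0-\sum_{k\ge1}\theta_k)>0$, and (a) gives $R\Gamma(E\otimes N_j)=0$ for all $j$.
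\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $L$ be very ample, and choose $b\gg a\gg0$. Take $r=1$, $N_1=\cO_X$, $\nu_1=0$, $L_0=L^a$ and $L_1=L^{a+b}$. Serre vanishing gives (a) and $V_1T_1=W_{11}$, and (c) holds because $0<v_1<w_{11}$. The fibres are integral, so $\dim UT_1\ge\dim T_1$ for $U\ne0$. For large $b$ we have $\rk T_1/w_{11}>1-1/v_1$, which gives (b). Now apply Theorem \ref{criterion}. If $n=1$, then $E\otimes H$ is Ulrich with respect to $H$.
\end{proof}

\section{Stable pairings on covers of a product of projective lines}\label{sec3}

Let $Z=(\bP^1_B)^n$, with coordinates $(u_i:v_i)$ on the $i$-th factor, and put $\one=(1,\dots,1)$. For $I\subset\{1,\dots,n\}$, let $Z_I$ be the subscheme where $v_i=0$ for all $i\notin I$. In this section, $g:Y\to Z$ is finite locally free of degree $d$, and we assume that
\begin{equation}\label{curves}
\text{each curve $g^{-1}(Z_{\{j\}})$ has integral geometric fibres over $B$.}
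\end{equation}
All cohomology is taken on a geometric fibre, and all constants are independent of that fibre.

Fix $0<\eta<1$. Call a pair $a,b\in\bZ^n$ \emph{$m$-admissible} if, for each $i$, the integers $a_i$ and $a_i+b_i$ have the same sign, and each of $|a_i|$, $b_i$, $|a_i+b_i|$ lies in $[\eta m,m/\eta]$. Let $\nu(a)$ be the number of negative entries of $a$.

\begin{proposition}\label{stable}
Let $M$ be a line bundle on $Y$. For $m\gg0$ and every $m$-admissible pair $(a,b)$ with $\nu=\nu(a)<n$, the pairing
\begin{equation}\label{pairing}
H^\nu(Y,M(a))\otimes H^0(Y,\cO_Y(b))\longrightarrow H^\nu(Y,M(a+b))
\end{equation}
is stable.
\end{proposition}

We first prove an inequality for all subspaces with a small additive error. Very small and very large subspaces are then treated separately.

\subsection{Two preliminary lemmas}
Over a field, the vanishing in the next lemma is proved in \cite[\S3]{Pi}. We recall the argument to make its uniformity clear.

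\begin{lemma}\label{vanish}
Let $\cG$ be a vector bundle of rank $d$ on $Z$. There is $c\ge1$ such that, if $|a_i|\ge c$ for all $i$, then $\cG(a)$ has cohomology only in degree $\nu(a)$. Its dimension is $d\prod_i|a_i|\cdot\bigl(1+O(1/\min_i|a_i|)\bigr)$.
\end{lemma}

\begin{proof}
Choose over $B$ the first $n$ steps of a left resolution of $\cG$ by sums of line bundles $\cO(-l\one)$. The kernels are locally free, so the resolution stays exact on fibres. If $c\ge l+2$ for all $l$ that occur, the K\"unneth formula shows that each term twisted by $\cO(a)$ has cohomology only in degree $\nu(a)$. Dimension shifting gives $H^i(\cG(a))=0$ for $i>\nu(a)$. The same argument for $\cG^\vee\otimes\omega_{Z/B}$, with Serre duality, treats $i<\nu(a)$. Finally, $\chi(\cG(a))$ has degree at most one in each $a_i$, and the coefficient of $\prod a_i$ is $d$.
\end{proof}

Put $\gamma=\eta^2/2$ and $\Phi(x)=x+\gamma x(1-x)$. For $0\le x'\le x\le1$ we have
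\begin{equation}\label{Phi}
\Phi(x)-\Phi(x')=(x-x')\bigl(1+\gamma(1-x-x')\bigr)\ge(x-x')^2 .
\end{equation}
We write $\mathbb E$ for the average of a function on a finite set.

\begin{lemma}\label{intervals}
Let $A,A',J$ be nonempty finite intervals in $\bZ$ with $A'=A+J$ or $A=A'-J$. Suppose that $\tau=|J|-1\ge\gamma\max(|A|,|A'|)$. Let $\alpha:A\to[0,1]$ and $\beta:A'\to[0,1]$ satisfy $\beta(y)\ge\Phi(\alpha(x))-\epsilon$ whenever $y-x\in J$, where $\epsilon\ge0$. Then $\mathbb E\beta\ge\Phi(\mathbb E\alpha)-\epsilon$.
\end{lemma}

\begin{proof}
For $S\subset A$, put $S'=(S+J)\cap A'$. We claim that $|S'|/|A'|\ge\Phi(|S|/|A|)$. We may assume $S\ne\varnothing$ and $S'\ne A'$. If $A'=A+J$, then $|A'|=|A|+\tau$ and $|S'|\ge|S|+\tau$, which gives the claim. If $A=A'-J$, then $|A|=|A'|+\tau$, and $(A'\setminus S')-J$ is a subset of $A\setminus S$ with at least $|A'|-|S'|+\tau$ elements. So $|S'|\ge|S|$, which again gives the claim.

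Let $p(s)$ be the proportion of $x\in A$ with $\Phi(\alpha(x))>s$. Applying the claim to these level sets and using \eqref{Phi}, we obtain
\begin{align*}
\mathbb E\beta+\epsilon\ \ge\ \int_0^1\Phi(p(s))\,ds
&=\mathbb E\,\Phi(\alpha)+\frac\gamma2\,\mathbb E_{x,x'}\bigl|\Phi(\alpha(x))-\Phi(\alpha(x'))\bigr|\\
&\ge\mathbb E\,\Phi(\alpha)+\gamma\bigl(\mathbb E\alpha^2-(\mathbb E\alpha)^2\bigr)=\Phi(\mathbb E\alpha).\qedhere
\end{align*}
\end{proof}

\subsection{Growth of subspaces under multiplication}

\begin{lemma}\label{growth}
Let $m\gg0$, let $(a,b)$ be $m$-admissible, and write \eqref{pairing} as $V\otimes T\to W$. Let $U\subset V$ be a subspace.
\begin{enumerate}
\item[(i)] If $\nu(a)<n$, then $\mu(UT)\ge\Phi(\mu(U))-O(1/m)$.
\item[(ii)] If $Y=Z$ and $M=\cO(l\one)$ for a fixed $l$, then $\mu(UT)\ge\Phi(\mu(U))$, for any value of $\nu(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $j$ with $a_j>0$. We prove the inequality for the corresponding pairing on $g^{-1}(Z_I)$, by induction on the sets $I$ containing $j$. Choose $c$ as in Lemma \ref{vanish} for the restrictions of $g_*M$ and $g_*\cO_Y$ to all the $Z_I$.

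For $I=\{j\}$ we are multiplying sections on an integral curve, by \eqref{curves}. Comparing orders of vanishing at a smooth point gives $\dim UT\ge\dim U+\dim T-1$ for $U\ne0$. Up to bounded errors, $V,T,W$ have dimensions $da_j$, $db_j$, $d(a_j+b_j)$. Hence
\[
\mu(UT)\ge\mu(U)+\frac{b_j}{a_j+b_j}(1-\mu(U))-O(1/m),
\]
which suffices.

Now let $i\in I\setminus\{j\}$. Let $V\otimes T\to W$ be the pairing for $I$, and $V'\otimes T'\to W'$ the pairing for $I\setminus\{i\}$. We use $u_i$ to trivialize the $i$-th twist along $v_i=0$. Let $V[x]$, $T[z]$, $W[y]$ be the groups $V,T,W$ with the $i$-th entry of the twist replaced by $x,z,y$ respectively. Put $J=[c+1,b_i]$. For $z\in J$, every $t'\in T'$ lifts to some $\tilde t\in T[z]$, and then $v_i^{\,b_i-z}\tilde t\in T$. There are two cases.

\smallskip\noindent
\emph{Case 1: $a_i>0$.} For $x\ge c+1$, Lemma \ref{vanish} gives exact sequences
\[
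0\to V[x-1]\xrightarrow{v_i}V[x]\to V'\to0 .
\]
Thus the $V[x]$ filter $V=V[a_i]$. Let $U_x\subset V'$ be the image of $U\cap V[x]$, and define $(UT)_y\subset W'$ in the same way. Put $A=[c+1,a_i]$ and $A'=A+J$.

\smallskip\noindent
\emph{Case 2: $a_i<0$.} For $x\le-c-1$, the exact sequences are
\[
0\to V'\to V[x]\xrightarrow{v_i}V[x+1]\to0 .
\]
Thus $V[x]$ is a quotient of $V$ for $a_i\le x\le-c$. Let $U_x$ be the intersection of $V'$ with the image of $U$ in $V[x]$, and define $(UT)_y$ in the same way. Put $A'=[a_i+b_i,-c-1]$ and $A=A'-J=[a_i,-2c-2]$.

\smallskip
In both cases, multiplication by $\tilde t$ maps the sequence for $V[x]$ to that for $W[x+z]$ and induces multiplication by $t'$ on $V'$. Therefore
\[
U_xT'\subset(UT)_y\qquad(x\in A,\ y\in A',\ y-x\in J).
\]
For $m\gg0$, the induction hypothesis lets us apply Lemma \ref{intervals} to $\alpha(x)=\mu(U_x)$ and $\beta(y)=\mu((UT)_y)$, with $\epsilon=O(1/m)$. By Lemma \ref{vanish}, the graded pieces indexed by $A$ and $A'$ account for all but a fraction $O(1/m)$ of $V$ and $W$. So $\mathbb E\alpha\ge\mu(U)-O(1/m)$ and $\mu(UT)\ge\mathbb E\beta-O(1/m)$. Since $\Phi$ is increasing and Lipschitz, this completes the induction.

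(ii) Absorb $l\one$ into $a$, and run the same induction starting from $I=\varnothing$, where all three spaces are one-dimensional. By the K\"unneth formula, we can now take $J=[0,b_i]$. The sequences of Case 1 are exact for all $x\ge0$, those of Case 2 are exact for all $x\le-2$, and $V[-1]=W[-1]=0$. Take $A=[0,a_i]$ and $A'=[0,a_i+b_i]$ in Case 1, and $A=[a_i,-2]$ and $A'=[a_i+b_i,-2]$ in Case 2. The graded pieces exhaust $V$ and $W$, so no error occurs.
\end{proof}

\begin{lemma}\label{small}
Let $\cG$ be a vector bundle of rank $d$ on $Z$. Let $m\gg0$, let $(a,b)$ be $m$-admissible, and put $V=H^{\nu(a)}(\cG(a))$, $W=H^{\nu(a)}(\cG(a+b))$ and $T_0=H^0(\cO_Z(b))$. If $U\subset V$ satisfies $0<\mu(U)\le1/(3d)$, then $\mu(UT_0)>\mu(U)$.
\end{lemma}

\begin{proof}
Embed $\cG$ over $B$ as a subbundle of some $\cO(l\one)^{\oplus N}$. Lemma \ref{vanish}, applied to the quotient bundle, gives inclusions $V\subset V_1^{\oplus N}$ and $W\subset W_1^{\oplus N}$, where $V_1,W_1$ are the corresponding groups for $\cO(l\one)$. By the same lemma, $\dim V/\dim V_1$ and $\dim W/\dim W_1$ are both $d+O(1/m)$. In particular, $\dim U\le\frac12\dim V_1$.

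Filter the direct sums by their summands. Each graded piece $U_h\subset V_1$ of $U$ has $\mu(U_h)\le1/2$, so Lemma \ref{growth}(ii) gives
\[
\dim UT_0\ge\sum_h\dim U_hT_0\ge\Bigl(1+\frac\gamma2\Bigr)\frac{\dim W_1}{\dim V_1}\dim U>\frac{\dim W}{\dim V}\dim U .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
Put $\cG=g_*M$ and $\epsilon_0=1/(3d)$. By Serre duality, the transposed pairing $W^\vee\otimes T_0\to V^\vee$ is the one attached to $\cG^\vee\otimes\omega_{Z/B}$ and the admissible pair $(-a-b,b)$. So Lemma \ref{small} applies to it as well. A line in $(VT)^\perp$ would be killed by $T_0$, contradicting that lemma. Hence $VT=W$.

Suppose that $0\ne U\subsetneq V$ and $\mu(UT)\le\mu(U)$. Lemma \ref{small} gives $\mu(U)>\epsilon_0$. The nonzero subspace $U'=(UT)^\perp$ satisfies $U'T_0\subset U^\perp$, so $\mu(U'T_0)\le\mu(U')$. Hence $\mu(U')>\epsilon_0$ as well. Thus $x=\min(\mu(U),1-\epsilon_0)$ lies in $[\epsilon_0,1-\epsilon_0]$ and satisfies $\mu(UT)\le x$. But Lemma \ref{growth}(i) gives
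\[
\mu(UT)\ge\Phi(x)-O(1/m)\ge x+\gamma\epsilon_0^2-O(1/m),
\]
a contradiction for $m\gg0$.
\end{proof}

\section{Existence of Ulrich bundles over a ring}

Let $f:X\to\bP^n_B$ and $H$ be as in Theorem \ref{thm1}. Then $X$ is flat over $B$ with Cohen--Macaulay fibres of dimension $n$. By the fibrewise criterion for flatness, every finite $B$-morphism $X\to\bP^n_B$ is therefore locally free.

\subsection{A projection with an integral curve section}
To arrange \eqref{curves}, we use the following theorem of Benoist \cite[Th\'eor\`eme 1.2]{Be}. Let $W$ be an integral closed subvariety of dimension at least two in a projective space over an algebraically closed field. The hypersurfaces of degree $e$ whose intersection with $W$ fails to be irreducible and generically reduced of codimension one form a set of codimension at least $e-1$.

\begin{lemma}\label{projection}
After a finite free extension of $B$, there is a finite morphism $\pi=(y_0:\dots:y_n):X\to\bP^n_B$ such that $\pi^*\cO(1)$ is a power of $H$ and the curve $\Gamma=\{y_2=\dots=y_n=0\}\subset X$ has integral geometric fibres.
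\end{lemma}

\begin{proof}
Write $f=(x_0:\dots:x_n)$. Choose $e_0\ge2$ and sections $s_1,\dots,s_N$ of $f^*\cO(e_0-1)$ which embed $X$. Put $e_1=\delta+2$, $e=e_0e_1$, $y_0=x_0^e$ and $y_1=x_1^e$. For $i=2,\dots,n$ we choose successively sections $y_i\equiv x_i^e\pmod{(x_0,x_1)}$ of $f^*\cO(e)$. Any such choice gives sections without common zeros, and hence a finite locally free morphism.

Suppose that $X_i=\{y_2=\dots=y_{i-1}=0\}$ has integral geometric fibres, where $X_2=X$. These fibres are Cohen--Macaulay of dimension at least two, and the locus $x_0=x_1=0$ has codimension two in them. Outside this locus, the sections
\[
x_0s_1,\dots,x_0s_N,\quad x_1s_1,\dots,x_1s_N,\quad x_i^{e_0}
\]
define an immersion into $\bP^{2N}$. Let $y_i$ range over the forms of degree $e_1$ in these sections in which the pure power of the last one has coefficient $1$. This is an affine chart of the space of hypersurfaces.

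The divisors $\{y_i=0\}\subset X_i$ form a flat projective family over this chart, so the locus where they are not geometrically integral is closed \cite[12.2.4]{EGA}. Each divisor is Cohen--Macaulay and has no component inside $x_0=x_1=0$. Benoist's theorem, applied to the closure of the image of a geometric fibre of $X_i$, therefore shows that this locus has codimension at least $e_1-1>\delta$ in every fibre. Lemma \ref{avoid} provides $y_i$.
\end{proof}

\subsection{Large multiples of the polarization}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $\pi$ as in Lemma \ref{projection}, with $\pi^*\cO(1)\cong H^\ell$. Define $\rho:Z\to\bP^n_B$ by
\[
\prod_{i=1}^n(u_i+v_i\zeta)=\sum_{h=0}^ny_h\zeta^h .
\]
This morphism is finite locally free, $\rho^*\cO(1)=\cO(\one)$, and each $Z_{\{j\}}$ maps isomorphically onto the line $y_2=\dots=y_n=0$. Let $Y=X\times_{\bP^n_B}Z$ be the fibre product of $\pi$ and $\rho$, with projections $\sigma:Y\to X$ and $g:Y\to Z$. Then $g^{-1}(Z_{\{j\}})\cong\Gamma$, so \eqref{curves} holds.

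Fix a small number $0<\epsilon<1/4$. Write $q=\ell m+h$ with $0\le h<\ell$, and put $s=\lfloor\epsilon m\rfloor$. Let $\mathbf e_k$ be the standard basis of $\bZ^n$. For $1\le j,k\le n$, set
\[
L_0=\cO_Y(m+s,\,2m+s,\dots,nm+s),\qquad L_k=L_0(s\one+s\mathbf e_k),\qquad N_j=\sigma^*H^{-jq}.
\]
Then $L_0\otimes N_j=M(a)$ and $L_k\otimes N_j=M(a+b)$, where
\[
M=\sigma^*H^{-jh},\qquad a_i=(i-j)m+s,\qquad b=s\one+s\mathbf e_k .
\]
Only finitely many line bundles $M$ occur as $q$ varies. For $q\gg0$ we have $a_j>0$, and $(a,b)$ is $m$-admissible for some $\eta$ depending only on $\epsilon$ and $n$. Lemma \ref{vanish} and Proposition \ref{stable} therefore give hypotheses (a) and (b) of Theorem \ref{criterion}, with $r=n$ and $\nu_j=j-1$.

It remains to check (c). Writing $\delta_{ik}$ for the Kronecker symbol, Lemma \ref{vanish} gives
\[
\lim_{q\to\infty}\frac{\rk W_{jk}}{\rk V_j}=\prod_{i=1}^n\frac{i-j+(2+\delta_{ik})\epsilon}{i-j+\epsilon},
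\]
and the right side tends to $2+\delta_{jk}$ as $\epsilon\to0$. The matrix $(2+\delta_{jk})$ is invertible. The solution of $\sum_k(2+\delta_{jk})x_k=1$ is $x_k=1/(2n+1)$, which is positive and has sum $n/(2n+1)<1$. By continuity, (c) holds if $\epsilon$ is small enough and $q\gg0$.

Let $E$ be the bundle given by Theorem \ref{criterion}, and put $U_q=\sigma_*E$. It is locally free of positive rank, and $R\Gamma(X,U_q\otimes H^{-jq})=R\Gamma(Y,E\otimes N_j)=0$ for $1\le j\le n$.
\end{proof}

\begin{remark}[Some hypothesis on the fibres is necessary]
Over a field, let $X\to\bP^1$ be the double cover with algebra $\cO\oplus\cO(1)$, where the second summand has square zero. A vector bundle $U$ on $X$ is an extension of $\overline U=U|_{\bP^1}$ by $\overline U(1)$. If $U$ is acyclic, then $H^0(\overline U(1))=H^1(\overline U)=0$, which forces $U=0$. So $X$ has no Ulrich vector bundle for any polarization. We do not know whether reduced geometric fibres suffice in Theorem \ref{thm1}.
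\end{remark}

\subsection{The given polarization in positive characteristic}

\begin{lemma}\label{free}
Let $\pi:X\to\bP^n_B$ be finite, with $B$ Noetherian, and let $E$ be Ulrich over $B$ with respect to $\pi^*\cO(1)$. There is a projective $B$-module $P$ such that $\pi_*(E\otimes_BP)$ is free of positive rank.
\end{lemma}

\begin{proof}
By Beilinson's resolution of the diagonal, the vanishings identify $\pi_*E$ with the pullback of the perfect complex $R\Gamma(X,E)$. Since $\pi_*E$ is a $B$-flat sheaf which is nonzero on each fibre, this complex is a projective module $P'$ of positive rank. By \cite[Chapter IX, Proposition 4.6]{Ba}, there is a projective module $P$ with $P'\otimes P$ free of positive rank.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use the Frobenius argument of \cite{Pi}. Take $H=f^*\cO(1)$ and $q=p^e\ge q_0$, and put $E=F^e_*U_q$, where $F$ is the absolute Frobenius. Since $B$ is regular and finitely generated, $F$ is finite and flat on $\bP^n_B$. So $f_*E=F^e_*f_*U_q$ is locally free of positive rank, and $E$ is flat over $B$. The projection formula gives
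\[
H^i(X,E\otimes H^{-j})\cong H^i(X,U_q\otimes H^{-jq})=0\qquad(i\ge0,\ 1\le j\le n).
\]
Now apply Lemma \ref{free}. If $X$ is smooth over $B$, then $X$ is regular, so $F$ is flat on $X$ and $E$ is locally free.
\end{proof}

\subsection{Passage to arbitrary rings, and the applications}\label{reduction}
Let $B$ now be any commutative ring. The data in Theorems \ref{thm1} and \ref{thm3} are finitely presented, so they descend, together with their flatness, to a finitely generated subring $B_0$ \cite[\S8, 11.2.6]{EGA}. The set of points of $\Spec B_0$ whose geometric fibre is not integral of dimension $n$ is constructible \cite[\S9]{EGA}, and its preimage in $\Spec B$ is empty. It therefore becomes empty after enlarging $B_0$. We construct the bundle over $B_0$ and pull it back. The vanishings persist because $R\Gamma$ commutes with base change.

For Theorem \ref{thm2}, we argue in the same way using Popescu's theorem \cite{Po}, by which a regular Noetherian $\mathbb F_p$-algebra is a filtered colimit of smooth ones. Since $f$ is affine, the isomorphism $f_*E\cong\cO^{\oplus N}$ is preserved by base change. This completes the proofs of the three theorems.

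\begin{proof}[Proof of Corollary \ref{cor}]
There is a finite morphism $f:X\to\bP^n_B$ with $f^*\cO(1)\cong H^\ell$ for some $\ell\ge1$. For local $B$, lift $n+1$ sections of a large power of $H$ having no common zero on the closed fibre. For rings of $S$-integers, this is arithmetic Noether normalization \cite{CMPT,GLL,BE}: on a projective scheme over $\bZ$ with fibres of dimension at most $n$, some power of any ample line bundle is generated by $n+1$ sections. We apply it to a projective closure of $X$ over the full ring of integers. As the fibres of $X$ are Cohen--Macaulay, $f$ is locally free, and Theorem \ref{thm1} gives the first assertion.

Let $B$ be regular local, and let $q=\ell m\ge q_0$. Composing $f$ with the $m$-th power map on coordinates makes $R=\bigoplus_{t\ge0}H^0(X,H^{qt})$ a finite graded algebra over $A=B[z_0,\dots,z_n]$, with $R_0=B$. By Lemma \ref{free}, some $M=A^{\oplus N}$ with $N>0$, generated in degree zero, is a graded $R$-module. Then $R_+M\subset M_{\ge1}=A_+M$, so $\mathfrak m_RM=\mathfrak m_AM$ for the homogeneous maximal ideals. After localization, $M$ is maximal Cohen--Macaulay and $\mathfrak m_A$ is generated by a system of parameters of $R$. Thus $M$ is an Ulrich module.
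\end{proof}

\begin{thebibliography}{99}

\bibitem{An} C. Anghel, \emph{Smooth counterexamples to the Eisenbud--Schreyer--Weyman Ulrich existence problem}, arXiv:2609.02718.

\bibitem{Ba} H. Bass, \emph{Algebraic $K$-theory}, Benjamin, 1968.

\bibitem{Be} O. Benoist, \emph{Le th\'eor\`eme de Bertini en famille}, Bull. Soc. Math. France \textbf{139} (2011).

\bibitem{BP} I. Biswas and J. Pine, \emph{On the triviality of direct image of coherent sheaves}, arXiv:2601.20460.

\bibitem{BE} J. Bruce and D. Erman, \emph{A probabilistic approach to systems of parameters and Noether normalization}, Algebra Number Theory \textbf{13} (2019).

\bibitem{Ch} L. N. Childs, \emph{Linearizing of $n$-ic forms and generalized Clifford algebras}, Linear Multilinear Algebra \textbf{5} (1978).

\bibitem{CMPT} T. Chinburg, L. Moret-Bailly, G. Pappas and M. J. Taylor, \emph{Finite morphisms to projective space and capacity theory}, J. Reine Angew. Math. \textbf{727} (2017).

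\bibitem{CH} I. Coskun and J. Huizenga, \emph{Brill--Noether problems, Ulrich bundles and the cohomology of moduli spaces of sheaves}, Mat. Contemp. \textbf{47} (2020).

\bibitem{CHS} I. Coskun, J. Huizenga and G. Smith, \emph{Stability and cohomology of kernel bundles on $\bP^n$}, Michigan Math. J. (2025).

\bibitem{CN} I. Coskun and H. Nuer, preprint, 2026. Statement as reported in \emph{ACM bundles on varieties of maximal Albanese dimension}, arXiv:2612.09578.

\bibitem{ES03} D. Eisenbud and F.-O. Schreyer, \emph{Resultants and Chow forms via exterior syzygies}, with an appendix by J. Weyman, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{ES09} D. Eisenbud and F.-O. Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{GLL} O. Gabber, Q. Liu and D. Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. \textbf{164} (2015).

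\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem{HUB} J. Herzog, B. Ulrich and J. Backelin, \emph{Linear maximal Cohen--Macaulay modules over strict complete intersections}, J. Pure Appl. Algebra \textbf{71} (1991).

\bibitem{IMW} S. B. Iyengar, L. Ma and M. E. Walker, \emph{Multiplicities and Betti numbers in local algebra via lim Ulrich points}, Algebra Number Theory \textbf{16} (2022).

\bibitem{Ki} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994).

\bibitem{KL} D. Krashen and M. Lieblich, \emph{The Clifford algebra of a finite morphism}, arXiv:1509.07195.

\bibitem{Lo} A. F. Lopez, \emph{On the existence of smooth varieties of any dimension carrying no Ulrich bundles for some very ample line bundle}, arXiv:2609.06678.

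\bibitem{Pi} J. Pine, \emph{Existence of Ulrich bundles on polarized surfaces and weakly Ulrich bundles on polarized varieties in positive characteristic}, arXiv:2610.28456.

\bibitem{Po} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986).

\bibitem{SV} A. Schofield and M. Van den Bergh, \emph{Semi-invariants of quivers for arbitrary dimension vectors}, Indag. Math. \textbf{12} (2001).

\end{thebibliography}

\end{document}
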